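\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Compact UDS in All Carnot Groups]{Compact Universal Differentiability Sets of Minkowski Dimension One in All Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carnot group, Lipschitz map, Pansu differentiable, universal differentiability set, Minkowski dimension}

\begin{abstract}
We prove that every Carnot group, of any rank and step, contains a compact set of Hausdorff and Minkowski dimension one in which each real-valued Lipschitz function has a point of Pansu differentiability. No smaller dimension is possible. This answers questions of Le Donne, Pinamonti and Speight. Even the existence of a measure zero set with this property was open in the free Carnot group of rank 2 and step 3.
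\end{abstract}

\maketitle

\section{Introduction}

By Rademacher's theorem, the points at which a Lipschitz function $f\colon\bbR^n\to\bbR$ fails to be differentiable form a Lebesgue null set. If $n=1$, every null set lies inside such an exceptional set \cite{Zah46}. Preiss \cite{Pre90} discovered that for $n\geq2$ there are null sets in which every Lipschitz function has a point of differentiability. A set with the latter property is called a \emph{universal differentiability set} (UDS). Dor\'e and Maleva \cite{DM11,DM12} found compact UDS of Hausdorff dimension one in $\bbR^n$, and Dymond and Maleva \cite{DM16} found compact UDS of Minkowski dimension one.

Pansu \cite{Pan89} extended Rademacher's theorem to Carnot groups with their Carnot-Carath\'eodory (CC) distance, so one can ask how small a UDS may be in that setting. Pinamonti and Speight \cite{PS17} constructed a measure zero UDS in the Heisenberg groups. Le Donne, Pinamonti and Speight \cite{LPS19} obtained a UDS of CC-Hausdorff dimension one in every group of step 2. The most general result so far is in \cite{PS20}, which reaches the same conclusion in groups having a `ball of uniformly deformable directions', such as the model filiform groups. All these sets are dense $G_\delta$ sets. For measures in place of sets, a converse to Pansu's theorem is proved in \cite{DMMPR}.

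Two problems raised in \cite{LPS19} are to find compact UDS of Hausdorff or Minkowski dimension one in step 2, and to decide what happens in higher step. In \cite{PS20} it is asked whether the free group $\bbF_{2,3}$ of rank 2 and step 3 has any UDS of measure zero. Our main theorem settles all of these.

\begin{theorem}\label{main}
Let $\bbG$ be any Carnot group. There is a compact set $N\subset\bbG$ with the following properties.
\begin{enumerate}
\item Every Lipschitz function $f\colon\bbG\to\bbR$ is Pansu differentiable at some point of $N$.
\item There is a constant $C$ such that, for $0<\delta<1/2$, the set $N$ can be covered by
\[\delta^{-1}\exp\big(C(\log(1/\delta))^{11/12}\big)\]
CC balls of radius $\delta$.
\end{enumerate}
The CC-Hausdorff dimension and the upper and lower CC-Minkowski dimensions of $N$ are all equal to one.
\end{theorem}

In particular $N$ has Haar measure zero unless $\bbG=\bbR$. The dimension is optimal (Remark \ref{lower}). To our knowledge, a compact UDS of dimension one is new in every non-abelian Carnot group, including the first Heisenberg group.

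The proofs in \cite{PS17,LPS19,PS20} follow an idea of Preiss. If $f$ is far from linear near a line, then a small detour from the line finds a larger slope, so an almost maximal directional derivative forces differentiability. In $\bbF_{2,3}$ the required detours do not exist, and even a maximal directional derivative does not imply differentiability, whatever its direction \cite{PS20}. Related rigidity holds in all free groups of step at least 3 \cite{SZ26}.

We keep Preiss's idea of gaining slope by detours, but use neither lines nor directional derivatives. After adding a time variable to the group in Section \ref{prelim}, we introduce \emph{arcs} in Section \ref{secarcs}. An arc stands for a curve whose velocity oscillates with some amplitude $\theta$ about a mean value. The oscillation removes the rigidity. An arc can be replaced by a chain of shorter arcs, even of much larger amplitude, and its endpoints can be moved (Lemma \ref{chain}).

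To find a point of differentiability we pass to shorter and shorter arcs. Informally, each subdivision loses about $\theta^2$ in slope. If $f$ is not close to linear, there is instead a detour which gains about $\theta^{5/3}$ (Proposition \ref{flat}). We keep $\theta$ above a threshold of order $j^{-6/11}$ at scale $2^{-j}$. The unavoidable losses are then summable, while only $O(j^{10/11})$ detours can occur before that scale. Since detours are rare, the set of points that can be reached has dimension one. We construct this set in Section \ref{secset}, prove the approximation by linear maps in Section \ref{secflat}, and prove Theorem \ref{main} in Section \ref{secuds}.

Several ingredients have precedents. Lemma \ref{semigroup}(2) and the use of Brouwer's theorem in Lemma \ref{chain} are arguments from control theory, due to Krener \cite{Kre74} and Sussmann \cite{Sus76}. Keeping a UDS small by limiting the number of detours is in the spirit of \cite{DM11,DM12,DM16}. To make the approximate differentials converge we use a sum of quadratic penalties, as in \cite{BP87}; compare also the game of Mal\'y and Zelen\'y \cite{MZ06}. We include proofs of all these steps.

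We have not optimized the exponent $11/12$. It would be interesting to know the best covering bound for a UDS, and whether it depends on the group. Our method uses the order of $\bbR$, and says nothing about vector-valued maps.

\section{Preliminaries}\label{prelim}

\subsection{Carnot groups}
We refer to \cite{BLU07} for background. Throughout, $\bbG$ is a Carnot group of rank $r$ and step $s$. Thus $\bbG$ is a simply connected Lie group with Lie algebra $V_1\oplus\cdots\oplus V_s$, where $[V_1,V_k]=V_{k+1}$, $V_{s+1}=0$ and $\dim V_1=r$. Identity elements are denoted by $1$. Fix an orthonormal basis $X_1,\ldots,X_r$ of $V_1$, let $d$ be the associated CC distance, and write $d(w)=d(1,w)$. This distance is left invariant, geodesic and doubling, and its closed balls are compact. The horizontal coordinates define a $1$-Lipschitz homomorphism $p\colon\bbG\to\bbR^r$.

\begin{definition}
A function $f\colon\bbG\to\bbR$ is \emph{Pansu differentiable} at $x$ if there is $\xi\in\bbR^r$ such that
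\[f(xw)-f(x)-\langle\xi,p(w)\rangle=o(d(w))\qquad\text{as }w\to1.\]
A set is a \emph{UDS} if it contains such a point for every Lipschitz $f\colon\bbG\to\bbR$.
\end{definition}

\begin{remark}\label{lower}
As observed in \cite{LPS19}, a UDS has CC-Hausdorff dimension at least one. Indeed, if $N$ has smaller dimension then its image under the first coordinate $p_1$ of $p$ is null. By \cite{Zah46} some Lipschitz $h\colon\bbR\to\bbR$ is differentiable at no point of $p_1(N)$. Then $h\circ p_1$ is Pansu differentiable at no point of $N$.
\end{remark}

\subsection{Adding a time variable}
Let $\bbF$ be the free Carnot group of step $s$ with $r+1$ orthonormal generators $T,Y_1,\ldots,Y_r$. Let $\|z\|$ be the CC distance from $1$ to $z\in\bbF$, and write $Y_w=\sum w_kY_k$ for $w\in\bbR^r$. A linear map from the horizontal layer of $\bbF$ to that of a Carnot group of step at most $s$ induces a group homomorphism. Its Lipschitz constant is the operator norm of the linear map. In this way we define:
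\begin{itemize}
\item $\pi\colon\bbF\to\bbG$ by $T\mapsto0$, $Y_k\mapsto X_k$, and $y:=p\circ\pi\colon\bbF\to\bbR^r$;
\item $\tau\colon\bbF\to\bbR$ by $T\mapsto1$, $Y_k\mapsto0$;
\item $\pi_Y\colon\bbF\to\bbF$ by $T\mapsto0$, $Y_k\mapsto Y_k$, whose image is the subgroup $\bbF_Y$ generated by the elements $\exp Y_w$;
\item for $v\in\bbR^r$ and $\theta,\ell>0$, the automorphism $H_{v,\theta,\ell}$ of $\bbF$ by
\[T\mapsto\ell(T+Y_v),\qquad Y_k\mapsto\ell\theta Y_k.\]
\end{itemize}
The maps $H_{0,1,\ell}$ are the dilations of $\bbF$, and
\begin{equation}\label{compose}
H_{v,\theta,\ell}\circ H_{v',\theta',\ell'}=H_{v+\theta v',\,\theta\theta',\,\ell\ell'}.
\end{equation}

A \emph{product map} is a map $\Phi\colon(0,\infty)^k\to\bbF$ of the form
\[\Phi(t)=\exp(t_1(T+Y_{w_1}))\cdots\exp(t_k(T+Y_{w_k})),\qquad w_1,\ldots,w_k\in\bbR^r.\]
Let $\Sigma$ be the semigroup of all values of product maps, $\overline\Sigma$ its closure and $\Omega$ its interior. Write $z\preceq z'$ if $z^{-1}z'\in\overline\Sigma$. This relation is closed, reflexive and transitive, and $z\preceq z'$ implies $\tau(z)\leq\tau(z')$. Each $H_{v,\theta,\ell}$ maps $\Sigma$ onto itself. Hence $\preceq$ is invariant under these automorphisms, as well as under left translations.

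\begin{lemma}\label{semigroup}
The following hold.
\begin{enumerate}
\item $\bbF_Y\subset\overline\Sigma$ and $\overline\Sigma\,\Omega\,\overline\Sigma\subset\Omega$.
\item Every $z\in\Omega$ equals $\Phi(t)$ for a product map $\Phi$ which is a submersion at $t$.
\item There is $g\in\Omega$ with $\tau(g)=1$ and $\pi_Y(g)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inclusion holds because $\exp(t(T+Y_{w/t}))\to\exp Y_w$ as $t\downarrow0$. Suppose $z\in\Omega$ and $a_n\to a$ with $a_n\in\Sigma$. Then $za=(zaa_n^{-1})a_n\in\Omega\Sigma\subset\Sigma$ for large $n$. So the open set $\Omega a$ lies in $\Sigma$, hence in $\Omega$. The same argument applies to $a\Omega$.

(2) Among all product maps $\Phi$ and points $t$, choose those for which the rank of $\Phi$ at $t$ is largest. The rank is constant near $t$, so $\Phi$ maps a neighborhood of $t$ onto a submanifold. Each field $T+Y_w$ is tangent to it, since otherwise appending a factor $\exp(t_{k+1}(T+Y_w))$ with small $t_{k+1}>0$ would increase the rank. These fields generate the Lie algebra, so $\Phi$ is a submersion at $t$. By dilation it is a submersion at $\lambda t$ for every $\lambda>0$. If $z\in\Omega$, then $\Phi(\lambda t)^{-1}z\in\Sigma$ for small $\lambda$. Appending the factors of this element to $\Phi$ proves (2).

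(3) With $\Phi$ and $t$ as above, $\Phi(t)\in\Omega$. Multiply it on the right by the factors $\exp(t_j(T-Y_{w_j}))$, $j=k,\ldots,1$. The result lies in $\Omega\cap\ker\pi_Y$, and a dilation makes $\tau$ equal to $1$.
\end{proof}

We fix such an element $g$ for the rest of the paper.

\section{Arcs and their subdivision}\label{secarcs}

\begin{definition}
An \emph{arc} is a quadruple $A=(A^-,v_A,\theta_A,\ell_A)\in\bbF\times\bbR^r\times(0,\infty)^2$. We call $v_A$ its \emph{velocity}, $\theta_A$ its \emph{amplitude} and $\ell_A$ its \emph{duration}. We put
\[H_A=H_{v_A,\theta_A,\ell_A},\qquad A^+=A^-H_A(g),\qquad d_A(z,z')=\|H_A^{-1}(z^{-1}z')\|.\]
A \emph{chain} from $z$ to $z'$ is a sequence of arcs $A_1,\ldots,A_n$ with $A_1^-=z$, $A_j^+=A_{j+1}^-$ and $A_n^+=z'$. The points $A_j^\pm$ are its \emph{nodes}.
\end{definition}

One may picture $A$ as the image of a fixed broken line from $1$ to $g$ under the map $z\mapsto A^-H_A(z)$. Since $A^-\preceq A^+$, the nodes of a chain increase with respect to $\preceq$. By \eqref{compose}, the map $z\mapsto xH_A(z)$ \emph{transports} chains to chains, changing parameters by the rule
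\[(v,\theta,\ell)\mapsto(v_A+\theta_Av,\ \theta_A\theta,\ \ell_A\ell).\]

The Lipschitz constant of $H_{v,\theta,\ell}$ is at most $\ell(1+|v|+\theta)$. Applying this to $H_A^{-1}H_B$ gives, for any two arcs,
\begin{equation}\label{compare}
d_A\leq\frac{\ell_B}{\ell_A}\Big(1+\frac{|v_B-v_A|+\theta_B}{\theta_A}\Big)d_B.
\end{equation}
Similarly, Lipschitz constants with respect to $d_A$ satisfy
\begin{equation}\label{lip}
\mathrm{Lip}_A(\pi)\leq\ell_A(|v_A|+\theta_A),\qquad \mathrm{Lip}_A(\tau)\leq\ell_A,\qquad \mathrm{Lip}_A(y-\tau v_A)\leq\ell_A\theta_A.
\end{equation}

The next lemma takes the place of the explicit curves constructed in \cite{LPS19,PS20}. It is important that the amplitudes may be large.

\begin{lemma}\label{chain}
For every compact $K\subset\Omega$ there are $C_K\geq1$ and $n_K$ with the following property. Let $z\in K$, $n\geq n_K$ and $\theta_1,\ldots,\theta_n\in(0,n^{3/4}]$. Then there is a chain $A_1,\ldots,A_n$ from $1$ to $z$ such that $v_{A_1}=v_{A_n}=0$ and, for all $j$,
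\[\ell_{A_j}=\tau(z)/n,\qquad\theta_{A_j}=\theta_j,\qquad|v_{A_j}|\leq C_K,\qquad\|A_j^\pm\|\leq C_K.\]
\end{lemma}

\begin{proof}
By compactness it suffices to treat all $z$ near a given $z_0\in\Omega$. Use exponential coordinates and a Euclidean norm on the Lie algebra. Lemma \ref{semigroup}(2) gives a product map $\Phi$, a closed Euclidean ball $\mathcal B$ centered at $z_0$, and a continuous map $z\mapsto t(z)$ on $\mathcal B$ with $\Phi(t(z))=z$. Thus $z\in\mathcal B$ is the endpoint of a broken line $\gamma_z\colon[0,\tau(z)]\to\bbF$ starting at $1$, with $\gamma_z'=T+Y_{u_z}$ for a uniformly bounded step function $u_z$.

Put $\ell=\tau(z)/n$ and let $\bar v_j$ be the mean of $u_z$ over $[(j-1)\ell,j\ell]$. Let $v_1=v_n=0$ and $v_j=\bar v_j$ otherwise. These vectors depend continuously on $z$. Define
\[a_j=H_{v_j,\theta_j,\ell}(g),\qquad b_j=\gamma_z((j-1)\ell)^{-1}\gamma_z(j\ell),\qquad G(z)=a_1\cdots a_n.\]
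All estimates below are uniform in $z\in\mathcal B$ and in the $\theta_j$.

Since $\tau(g)=1$ and $\pi_Y(g)=1$, the vector $\log g-T$ is a linear combination of brackets, each containing at least one $T$ and at least one $Y_k$. As $\ell=O(n^{-1})$ and $\ell\theta_j=O(n^{-1/4})$, it follows that
\[\log a_j=\ell(T+Y_{v_j})+O(n^{-5/4}).\]
The Baker-Campbell-Hausdorff formula gives $\log b_j=\ell(T+Y_{\bar v_j})+O(n^{-2})$. Hence
\[\sum_j(|\log a_j|+|\log b_j|)=O(1),\qquad\sum_j|\log a_j-\log b_j|=O(n^{-1/4}).\]
By the same formula, the logarithm of a product is a sum of brackets of length at most $s$ in the logarithms of the factors, with coefficients bounded independently of the number of factors. Therefore
\[|\log(a_1\cdots a_j)-\log\gamma_z(j\ell)|=O(n^{-1/4})\qquad\text{for }1\leq j\leq n.\]
In particular the partial products are bounded. For large $n$, the continuous map $G$ moves each point of $\mathcal B$ by at most half the radius of $\mathcal B$.

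Let $z$ lie in the concentric ball of half the radius. By Brouwer's theorem the map $z'\mapsto z+z'-G(z')$ has a fixed point $z'\in\mathcal B$. Then $G(z')=z$ and $\tau(z')=\tau(G(z'))=\tau(z)$. The arcs $(a_1\cdots a_{j-1},v_j,\theta_j,\ell)$ associated with $z'$ form the required chain.
\end{proof}

\subsection{Choice of constants}
We fix the following constants in order. They depend only on $\bbG$.
\begin{itemize}
\item $C_0,n_0$ are given by Lemma \ref{chain} for $K=\{g\}$. Note that $\|g\|\leq C_0$.
\item $m\geq\max\{n_0,64\}$ is an integer with $m^{2/3}\geq4C_0$.
\item $R_0=3m^2C_0+1$ and $R=10m^4(R_0+1)$.
\item $C_1,n_1$ are given by Lemma \ref{chain} for
\[K_1=\{z_1gz_2\colon z_1,z_2\in\overline\Sigma,\ \|z_1\|,\|z_2\|\leq R\}.\]
This is a compact subset of $\Omega$ by Lemma \ref{semigroup}(1), and $1\leq\tau\leq1+2R$ on $K_1$.
\item $M\geq\max\{n_0,n_1,48\}$ is an odd integer so large that, with $\varepsilon:=9m^2C_0/M$,
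\begin{equation}\label{Mlarge}
M^{3/4}\geq2C_1,\qquad M^{1/4}\geq2(1+2R),\qquad\varepsilon(R+C_1+2C_0+R_0)\leq1.
\end{equation}
\item $\Lambda=3M$, $\Gamma=\Lambda^{120}$ and $c=1/(8\Gamma)$.
\item $(c_1,\ldots,c_M)$ is the probability vector with $c_j=c$ for $j\neq(M+1)/2$. All its entries are at least $c$.
\end{itemize}
From now on $C$ denotes a constant which may change from line to line. It depends only on $\bbG$, and on the parameter $b$ in statements where one appears.

\subsection{Children of an arc}
For $0<\ell\leq1$ define the increasing function
\[\sigma(\ell)=(1+\log(1/\ell))^{-6/11}.\]
An arc $A$ is \emph{admissible} if $\ell_A\leq1$ and $\theta_A\geq\sigma(\ell_A)$. For each admissible $A$ we fix, once and for all, a chain $A_1,\ldots,A_M$ from $A^-$ to $A^+$ such that
\begin{gather*}
\theta_{A_j}=\theta_A,\quad v_{A_j}=v_A\qquad\text{for }j=1,M,\\
\theta_{A_j}=\max\{\theta_A/2,\sigma(\ell_A)\}\qquad\text{for }1<j<M,\\
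\ell_{A_j}=\ell_A/M,\quad|v_{A_j}-v_A|\leq C_0\theta_A,\quad d_A(A^-,A_j^\pm)\leq C_0\qquad\text{for all }j.
\end{gather*}
It is obtained by transporting a chain from $1$ to $g$ given by Lemma \ref{chain}. We call the $A_j$ the \emph{children} of $A$. They are admissible, $\theta_A/2\leq\theta_{A_j}\leq\theta_A$, and \eqref{compare} gives
\begin{equation}\label{contract}
d_A\leq(3C_0/M)\,d_{A_j}\leq\tfrac12d_{A_j}.
\end{equation}

We will measure slopes using averages over arcs, rather than values at their endpoints. For $(j_1,j_2,\ldots)\in\{1,\ldots,M\}^{\mathbb N}$, the starting points of $A_{j_1},(A_{j_1})_{j_2},\ldots$ converge by \eqref{contract}. Let $\mu_A$ be the distribution of the limit when the $j_k$ are independent with law $(c_j)$. Then
\begin{equation}\label{measure}
\mu_A=\sum_{j=1}^Mc_j\mu_{A_j},\qquad\int\tau\dd\mu_A=\tau(A^-)+\frac{\ell_A}2,
\end{equation}
where the second identity uses the symmetry of $(c_j)$. Every $z$ in the support of $\mu_A$ satisfies
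\begin{equation}\label{support}
A^-\preceq z\preceq A^+,\qquad d_A(z,A^\pm)\leq3C_0.
\end{equation}

\section{A compact set of Minkowski dimension at most one}\label{secset}

In this section we build a tree of nested compact subsets of $\bbF$. The set $N$ is obtained from those branches which use few detours. The construction does not depend on any Lipschitz function.

\subsection{Pairs and descents}

\begin{definition}
A \emph{pair} is a chain $S=(A,B)$ of two admissible arcs such that
\[\ell_A/\ell_B,\ \theta_A/\theta_B\in[1/m,m],\qquad|v_A-v_B|\leq m\min\{\theta_A,\theta_B\}.\]
Writing $e(A)=\theta_A^{3/2}\ell_A$, we put
\[\ell(S)=\max\{\ell_A,\ell_B\},\qquad\theta(S)=\max\{\theta_A,\theta_B\},\qquad e(S)=\min\{e(A),e(B)\}.\]
The \emph{cell} of $S$ is the nonempty compact set
\[U(S)=\{z\in\bbF\colon A^-\preceq z\preceq B^+,\ d_A(A^+,z)\leq R_0\}.\]
We define $U^*(S)$ in the same way, with $R_0+1$ in place of $R_0$. The \emph{slope} on $S$ of a continuous function $\psi$ on $\bbF$ is
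\[\Delta_S\psi=\frac2{\ell_A+\ell_B}\Big(\int\psi\dd\mu_B-\int\psi\dd\mu_A\Big).\]
Finally, we put $v(S)=\Delta_Sy\in\bbR^r$.
\end{definition}

For a pair, \eqref{compare} gives
\begin{equation}\label{neighbor}
d_A\leq3m^2d_B,\qquad d_B\leq3m^2d_A.
\end{equation}
By \eqref{measure} we have $\Delta_S\tau=1$, so $v(S)-v_A=\Delta_S(y-\tau v_A)$. Using \eqref{lip}, \eqref{support} and \eqref{neighbor} we obtain, for any $1$-Lipschitz $f\colon\bbG\to\bbR$,
\begin{gather}
|v(S)-v_A|+|v(S)-v_B|\leq C\theta(S),\label{velocity}\\
|\Delta_S(f\circ\pi)|+\ell(S)^{-1}\operatorname{diam}\pi(U(S))\leq C(|v(S)|+\theta(S)).\label{size}
\end{gather}

Given a pair $S=(A,B)$, we always denote by $I_1,\ldots,I_{2M}$ the children of $A$ followed by those of $B$. Each $S^k:=(I_k,I_{k+1})$, $1\leq k<2M$, is again a pair. For $k\neq M$ this follows from $m\geq4C_0$. For $k=M$ the amplitudes, the velocities and the ratio of durations are those of $S$. We call $k$ \emph{inner} if $4\leq k\leq2M-4$, and \emph{outer} otherwise.

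\begin{definition}
A \emph{state} $(S,i)$ consists of a pair and an integer $i\geq0$. Its \emph{tolerance} is $E(S,i)=\Lambda^ie(S)$. Its \emph{descents} are the states $(S^k,i^{(k)})$, $1\leq k<2M$, where $i^{(k)}=i+1$ for outer $k$ and $i^{(k)}=\max\{i-1,0\}$ for inner $k$.
\end{definition}

The tolerance will be the error in a linear approximation of $f$. That approximation is available only on inner descents. The purpose of the counter $i$ is to stop the tolerance from decreasing on outer ones.

\subsection{Detours}
Let $S=(A,B)$ be a pair and let $I$ be one of $I_1,\ldots,I_{2M}$. We say that a couple of points $(z,z')$ \emph{straddles} $I$ if
\[A^-\preceq z\preceq I^-,\qquad I^+\preceq z'\preceq B^+,\qquad d_I(z,I^-)\leq R,\qquad d_I(I^+,z')\leq R.\]
We join such points by a chain whose arcs become shorter, and oscillate more, towards both ends.

\begin{lemma}\label{whitney}
Let $(S,i)$ be a state with tolerance $E$, let $(z,z')$ straddle $I$, and put $n=\Lambda^{8(i+1)}$. There is a chain from $z$ to $z'$, any two consecutive arcs of which form a pair, with the following properties.
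\begin{enumerate}
\item Each arc $J$ of the chain satisfies $E\leq e(J)\leq CE$.
\item Each arc $J$ satisfies $\ell_J\leq\ell_I$, $\theta_J\geq\theta_I$, $|v_J-v_I|\leq\theta_J$, $d_I\leq d_J$ and $d_I(z,J^\pm)\leq C_1+2C_0$.
\item The first and last arcs have amplitude at least $1$.
\item At most $n$ arcs have amplitude $n^{3/4}\theta_I$. Each of the others has amplitude $m^{2k/3}n^{3/4}\theta_I<m^{2/3}$ for some $k\geq1$, and there are at most $2m$ of them for each $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\zeta=H_I^{-1}(z^{-1}z')$ lies in $K_1$. Apply Lemma \ref{chain} to $\zeta$ with $n$ amplitudes equal to $n^{3/4}$, and transport the chain by $zH_I(\cdot)$. We get a chain from $z$ to $z'$, whose arcs we say have level $0$. They satisfy
\[\ell_J=\tau(\zeta)\ell_I/n,\qquad\theta_J=n^{3/4}\theta_I,\qquad e(J)=\tau(\zeta)\Lambda^{i+1}e(I).\]
Since $e(S)/\Lambda\leq e(I)\leq Ce(S)$, they satisfy (1). By \eqref{Mlarge} we have $|v_J-v_I|\leq C_1\theta_I\leq\theta_J/2$ and $\ell_J\leq\ell_I$. By \eqref{compare} and \eqref{Mlarge},
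\[d_I\leq(1+2R)n^{-1}(1+C_1+n^{3/4})\,d_J\leq d_J.\]
The nodes are within $d_I$-distance $C_1$ of $z$.

Suppose the first or last arc $J$ of the current chain has level $k$ and $\theta_J<1$. Take a chain from $1$ to $g$ given by Lemma \ref{chain} with $m$ amplitudes equal to $m^{2/3}$, transport it by $J^-H_J(\cdot)$, and substitute it for $J$. The new arcs $J'$ have level $k+1$ and satisfy
\[\ell_{J'}=\ell_J/m,\qquad\theta_{J'}=m^{2/3}\theta_J,\qquad e(J')=e(J),\qquad|v_{J'}-v_J|\leq\theta_{J'}/4.\]
Repeat this at both ends until (3) holds. Then (1) and (4) are clear.

We have $d_J\leq m^{-1}(1+C_0+m^{2/3})d_{J'}\leq\frac12d_{J'}$, so $d_I\leq2^{-k}d_J$ at level $k$. The nodes created inside $J$ are therefore within $d_I$-distance $2^{-k}C_0$ of $J^-$. Also, by induction, $|v_{J'}-v_I|\leq\theta_{J'}/4+\theta_J\leq\theta_{J'}$. This proves (2), which implies that all the arcs are admissible.

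Two consecutive arcs of the same level have equal durations and amplitudes, and their velocities differ by at most that amplitude. When $J$ is replaced, its neighbor has the same level as $J$ and is never replaced itself. The new arc adjacent to this neighbor has velocity $v_J$, amplitude $m^{2/3}\theta_J$ and duration $\ell_J/m$. Hence consecutive arcs always form a pair.
\end{proof}

\begin{definition}\label{detour}
Let $(S,i)$ be a state. For each $I\in\{I_1,\ldots,I_{2M}\}$, fix a maximal $\theta_I^{3/2}$-separated set of couples straddling $I$, where the distance between couples is the larger of the $d_I$-distances between their coordinates. For each of the chosen couples fix a chain as in Lemma \ref{whitney}. The \emph{detours} of $(S,i)$ are the states $(S',0)$, where $S'$ consists of two consecutive arcs of one of these chains. A \emph{successor} of a state is a descent or a detour.
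\end{definition}

\begin{lemma}\label{successor}
A state $(S,i)$ has at most $C\Lambda^{8i}(1+1/\theta(S))^C$ successors. Each successor $(S',i')$ satisfies
\[U(S')\subset U(S),\qquad\ell(S')\leq\ell(S)/M,\qquad E(S',i')\geq\Lambda^{-2}E(S,i).\]
If it is an outer descent or a detour, then $E(S',i')\geq E(S,i)$.
\end{lemma}

\begin{proof}
The space $(\bbF,d_I)$ is isometric to $\bbF$, hence doubling, and $\theta_I\geq\theta(S)/2m$. Together with Lemma \ref{whitney}(4) this bounds the number of successors. The claims about $\ell$ and $E$ follow from Lemma \ref{whitney} and the inequality $e(S^k)\geq e(S)/\Lambda$.

Write $S=(A,B)$ and $S'=(A',B')$, and let $\zeta\in U(S')$. By construction $A^-\preceq A'^-\preceq\zeta\preceq B'^+\preceq B^+$. Let $I=A'$ for a descent, and let $I$ be the straddled arc for a detour. In both cases $d_I\leq d_{A'}$ and $d_I(I^-,A'^+)\leq R+C_1+2C_0$. By \eqref{contract} and \eqref{neighbor} we have $d_A\leq\varepsilon d_I$ and $d_A(A^+,I^-)\leq3m^2C_0$. Hence, using \eqref{Mlarge},
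\[d_A(A^+,\zeta)\leq3m^2C_0+\varepsilon(R+C_1+2C_0+R_0)\leq R_0.\qedhere\]
\end{proof}

\subsection{The set}
Let $S_0$ be the pair formed by the arcs $(1,0,1,1)$ and $(g,0,1,1)$, and let $i_0=0$.

\begin{definition}\label{route}
A \emph{route} is a sequence of states $(S_j,i_j)_{j\geq0}$, starting from $(S_0,i_0)$, in which each state is obtained from the previous one by a descent or a detour. Step $j$ leads from $S_j$ to $S_{j+1}$. The route has \emph{budget} $b\geq1$ if
\[|v(S_j)|\leq b,\quad\Gamma^{i_j}\theta(S_j)^2\leq b\quad\text{for all }j,\qquad\sum_{\text{step $j$ is a detour}}\theta(S_{j+1})^{5/3}\leq b.\]
Let $N_b\subset\bbG$ be the closure of the union of the sets $\pi(\bigcap_jU(S_j))$ over all routes with budget $b$.
\end{definition}

\begin{proposition}\label{count}
For each $b\geq1$ the set $N_b$ is compact and satisfies the covering bound of Theorem \ref{main}(2).
\end{proposition}

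\begin{proof}
The set is closed and contained in $\pi(U(S_0))$, hence compact. Let $0<\delta<1/2$ and $L=1+\log(1/\delta)$. Given a route with budget $b$, let $j$ be the last index with $\ell(S_j)\geq\delta$. Then $M^j\leq1/\delta$, so $j\leq L$. For $k\leq j$, admissibility gives $\theta(S_k)\geq L^{-6/11}$. This has two consequences. The number $q$ of detours before $S_j$ is at most $bL^{10/11}$. Also $\Lambda^{8i_k}\leq\Gamma^{i_k}\leq bL^2$, so each of these states has at most $CL^C$ successors.

We count the possibilities for $S_{j+1}$. The detours split the route up to $S_j$ into $q+1$ runs of descents, of lengths $k_0,\ldots,k_q\in[0,L]$ with sum at most $j$. A run of $k$ descents from a given state ends at two consecutive arcs among the $2M^k$ descendants of generation $k$, with a counter at most $L$. So it ends at one of at most $4LM^k$ states. For fixed $q,k_0,\ldots,k_q$ the number of possible $S_{j+1}$ is therefore at most
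\[(CL^C)^{q+1}M^{k_0+\cdots+k_q}\leq(CL^C)^{q+1}\delta^{-1}.\]
Summing over $k_0,\ldots,k_q$ and $q\leq bL^{10/11}$ gives at most $\delta^{-1}\exp(CL^{11/12})$ possibilities. The corresponding sets $\pi(U(S_{j+1}))$ are compact, so they cover $N_b$. By \eqref{size} they have diameter at most $C\delta$. Replacing $\delta$ by $\delta/C$ completes the proof.
\end{proof}

\section{Absence of profitable detours implies approximate linearity}\label{secflat}

Fix a $1$-Lipschitz function $f\colon\bbG\to\bbR$. A \emph{penalty} is a function $P\colon\bbR^r\to\bbR$ such that $P(v)-2|v|^2$ is affine. Thus
\begin{equation}\label{taylor}
P(v')=P(v)+\langle\nabla P(v),v'-v\rangle+2|v'-v|^2.
\end{equation}
We define the \emph{value} of a state by
\[W_P(S,i)=\Delta_S(f\circ\pi)-P(v(S))-\kappa\Gamma^i\theta(S)^2,\]
where $\kappa$ is fixed by the next lemma. The lemma says that one can always descend with very little loss of value.

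\begin{lemma}\label{descent}
There is $\kappa\geq1$, depending only on $\bbG$, such that for every penalty $P$, every state $(S,i)$ has a descent $(S',i')$ with
\[W_P(S',i')\geq W_P(S,i)+\theta(S)^2-\kappa\,\sigma(\ell(S))^2.\]
\end{lemma}

\begin{proof}
Write $S=(A,B)$, $\theta=\theta(S)$ and $\sigma=\sigma(\ell(S))$. Let $\beta_k=c_1+\cdots+c_k$ for $k\leq M$ and $\beta_k=c_{k-M+1}+\cdots+c_M$ for $M<k<2M$. Put
\[\omega_k=\beta_k\frac{\ell_{I_k}+\ell_{I_{k+1}}}{\ell_A+\ell_B}\leq\frac{2\beta_k}M.\]
By \eqref{measure} and summation by parts, $\Delta_S\psi=\sum_k\omega_k\Delta_{S^k}\psi$ for every $\psi$. Taking $\psi=\tau$ and $\psi=y$ gives $\sum\omega_k=1$ and $\sum\omega_kv(S^k)=v(S)$. By \eqref{velocity} and the definition of children, $|v(S^k)-v(S)|\leq C\theta$. So \eqref{taylor} yields a constant $C_2$ such that
\begin{equation}\label{variance}
\sum_k\omega_kP(v(S^k))\leq P(v(S))+C_2\theta^2.
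\end{equation}

We claim that
\begin{equation}\label{reserve}
\sum_k\omega_k\Gamma^{i^{(k)}}\theta(S^k)^2\leq\tfrac12\Gamma^i\theta^2+\sigma^2.
\end{equation}
Note that $\theta(S^k)\leq\theta$ for all $k$. The six outer indices have $\beta_k\leq3c$. Their total weight is at most $36c/M\leq c$, so they contribute at most $c\Gamma^{i+1}\theta^2=\Gamma^i\theta^2/8$. If $i\geq1$, the inner indices contribute at most $\Gamma^{i-1}\theta^2\leq\Gamma^i\theta^2/8$. If $i=0$, the indices $M-1,M,M+1$ contribute at most $6\theta^2/M\leq\theta^2/8$, and all other inner indices satisfy $\theta(S^k)^2\leq\theta^2/4+\sigma^2$. This proves \eqref{reserve}.

Let $\kappa=2C_2+2$. Then \eqref{variance} and \eqref{reserve} give
\[\sum_k\omega_kW_P(S^k,i^{(k)})\geq W_P(S,i)+\theta^2-\kappa\sigma^2,\]
and the value of some descent is at least this average.
\end{proof}

Call a detour $(S',0)$ of $(S,i)$ \emph{profitable} for $P$ if
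\[W_P(S',0)\geq W_P(S,i)+\theta(S')^{5/3}.\]
The following proposition is our substitute for the implication `almost maximality implies differentiability' of \cite{Pre90,LPS19}.

\begin{proposition}\label{flat}
Let $(S,i)$ be a state with tolerance $E$, let $P$ be a penalty and put $\xi=\nabla P(v(S))$. Suppose that $|v(S)|$, $|\xi|$ and $\Gamma^i\theta(S)^2$ are at most $b$, and that no detour of $(S,i)$ is profitable for $P$. If $k$ is inner and $x\in\pi(U(S^k))$, then
\[|f(xw)-f(x)-\langle\xi,p(w)\rangle|\leq CE\qquad\text{whenever }d(w)\leq\theta_{I_k}\ell_{I_k}.\]
\end{proposition}

\begin{proof}
Define $D\colon\bbF\to\bbR$ by
\[D=f\circ\pi-\langle\xi,y\rangle-\alpha\tau,\qquad\text{where }\alpha=\Delta_S(f\circ\pi)-\langle\xi,v(S)\rangle.\]
Then $\Delta_SD=0$, and $|\alpha|\leq C$ by \eqref{size}. By \eqref{lip}, any arc $J$ satisfies
\begin{equation}\label{lipD}
\mathrm{Lip}_J(D)\leq C\ell_J(1+|v_J|+\theta_J).
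\end{equation}

\medskip
\emph{An upper bound for increments.} We first show that, for each $I\in\{I_1,\ldots,I_{2M}\}$,
\begin{equation}\label{onesided}
D(z')\leq D(z)+CE\qquad\text{whenever $(z,z')$ straddles }I.
\end{equation}
By \eqref{lipD}, moving a point by $d_I$-distance $\theta_I^{3/2}$ changes $D$ by at most $Ce(I)\leq CE$. So we may assume that $(z,z')$ is one of the couples chosen in Definition \ref{detour}. Consider its chain.

The hypothesis gives $\theta_I\leq\theta(S)\leq C\Lambda^{-60i}$. Summing over the arcs $J$ of the chain, Lemma \ref{whitney}(4) gives
\begin{equation}\label{sumtheta}
\sum_J\theta_J^{1/6}\leq n^{9/8}\theta_I^{1/6}+C\leq C\Lambda^{9i}\Lambda^{-10i}+C\leq C.
\end{equation}
In particular $\theta_J\leq C$, and hence $|v_J|\leq C$, for all these arcs.

Let $S'=(J,J')$ be two consecutive arcs. By Lemma \ref{whitney}(2), \eqref{velocity} and $\theta(S)\leq2m\theta_I$, we have $|v(S')-v(S)|\leq C\theta_J$. Since $(S',0)$ is not profitable, \eqref{taylor} gives
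\begin{align*}
\Delta_{S'}D&=\Delta_{S'}(f\circ\pi)-\Delta_S(f\circ\pi)-\langle\xi,v(S')-v(S)\rangle\\
&\leq\theta(S')^{5/3}+\kappa\theta(S')^2+2|v(S')-v(S)|^2\leq C\theta_J^{5/3}.
\end{align*}
Therefore, by Lemma \ref{whitney}(1),
\[\int D\dd\mu_{J'}-\int D\dd\mu_J\leq C\ell_J\theta_J^{5/3}=Ce(J)\theta_J^{1/6}\leq CE\theta_J^{1/6}.\]
Sum this along the chain and use \eqref{sumtheta}. The average of $D$ over the last arc exceeds its average over the first arc by at most $CE$. These two arcs have amplitude at least $1$, so their durations are at most $CE$. By \eqref{lipD} and \eqref{support}, the two averages are within $CE$ of $D(z')$ and $D(z)$ respectively. This proves \eqref{onesided}.

\medskip
\emph{The oscillation of $D$ on an inner cell.} Put $a_0=D(I_1^-)$, $a_j=D(I_j^+)$ and $u_j=\int D\dd\mu_{I_j}$. The couple $(I_j^-,I_j^+)$ straddles $I_j$. If $z$ is in the support of $\mu_{I_j}$, then \eqref{support} and \eqref{neighbor} show that $(z,I_{j+1}^+)$ straddles $I_{j+1}$ and $(I_{j-1}^-,z)$ straddles $I_{j-1}$. So, whenever the indices are in range, \eqref{onesided} gives
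\begin{equation}\label{nodes}
a_j\leq a_{j-1}+CE,\qquad a_{j+1}\leq u_j+CE,\qquad u_j\leq a_{j-2}+CE.
\end{equation}
Combining these, $u_{M+j}-u_j\leq CE$ for $1\leq j\leq M$. On the other hand, $\Delta_SD=0$ and \eqref{measure} give $\sum_{j=1}^Mc_j(u_{M+j}-u_j)=0$. Since every $c_j\geq c$, we conclude that
\begin{equation}\label{twosided}
|u_{M+j}-u_j|\leq CE\qquad\text{for }1\leq j\leq M.
\end{equation}

Now let $k$ be inner and $z\in U^*(S^k)$. Then $I_{k-1}^+\preceq z\preceq I_{k+2}^-$. By \eqref{neighbor}, both $d_{I_{k-1}}(I_{k-1}^+,z)$ and $d_{I_{k+2}}(z,I_{k+2}^-)$ are at most
\[3m^2\big(3m^2(R_0+1)+C_0\big)\leq R.\]
Hence $(I_{k-1}^-,z)$ straddles $I_{k-1}$ and $(z,I_{k+2}^+)$ straddles $I_{k+2}$, so
\[a_{k+2}-CE\leq D(z)\leq a_{k-2}+CE.\]
Let $j=\min\{k-3,M\}$. Then $j\geq1$, $j+1\leq k-2$ and $M+j-2\geq k+2$. By \eqref{nodes},
\[u_{M+j}-CE\leq D(z)\leq u_j+CE.\]
In view of \eqref{twosided}, the oscillation of $D$ on $U^*(S^k)$ is at most $CE$.

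\medskip
\emph{Return to $\bbG$.} Let $x=\pi(z)$ with $z\in U(S^k)$, and let $d(w)\leq\theta_{I_k}\ell_{I_k}$. Take a geodesic from $1$ to $w$ and lift it to $\bbF$, using the same controls for $Y_1,\ldots,Y_r$. The lift ends at a point $\zeta\in\bbF_Y$ with $\pi(\zeta)=w$, $\tau(\zeta)=0$ and $\|H_{I_k}^{-1}(\zeta)\|\leq1$. Lemma \ref{semigroup}(1) gives $z\preceq z\zeta\preceq z$, so $z\zeta\in U^*(S^k)$. The proposition follows, since
\[D(z\zeta)-D(z)=f(xw)-f(x)-\langle\xi,p(w)\rangle.\qedhere\]
\end{proof}

\section{A universal differentiability set in every Carnot group}\label{secuds}

We now choose a route adapted to a given function, taking a profitable detour whenever there is one. The penalty is adjusted along the way so that the velocities converge.

\begin{proposition}\label{uds}
There is $b\geq1$, depending only on $\bbG$, such that $N_b$ is a UDS.
\end{proposition}

\begin{proof}
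It suffices to consider a $1$-Lipschitz function $f\colon\bbG\to\bbR$.

\medskip
\emph{Construction of the route.} We define inductively a route $(S_j,i_j)$ and points $q_{j,l}\in\bbR^r$ for $l\geq1$. Write $v_j=v(S_j)$, $\theta_j=\theta(S_j)$, $\ell_j=\ell(S_j)$, $E_j=E(S_j,i_j)$ and
\[P_j(v)=|v|^2+\sum_{l=1}^\infty2^{-l}|v-q_{j,l}|^2.\]
Start with $q_{0,l}=v_0$ for all $l$. If $(S_j,i_j)$ has a detour which is profitable for $P_j$, let $(S_{j+1},i_{j+1})$ be such a detour. Otherwise let it be a descent given by Lemma \ref{descent} for $P_j$. If $|v_{j+1}-q_{j,l}|\geq2^{-l}$, put $q_{j+1,l}=v_{j+1}$ and say that $l$ is \emph{reset} at step $j$. For the other $l$ put $q_{j+1,l}=q_{j,l}$. Thus
\begin{equation}\label{anchor}
|v_j-q_{j,l}|<2^{-l}\qquad\text{for all }j,l.
\end{equation}
In particular the series defining $P_j$ converges, and $P_j$ is a penalty.

\medskip
\emph{The route has bounded budget.} Let $W_j=W_{P_j}(S_j,i_j)$. Let $G_j=\theta_{j+1}^{5/3}$ if step $j$ is a detour and $G_j=\theta_j^2$ if it is a descent. Resetting $l$ lowers the penalty at $v_{j+1}$ by at least $8^{-l}$, so
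\begin{equation}\label{monotone}
W_{j+1}\geq W_j+G_j+\sum_{l\text{ reset at step }j}8^{-l}-\kappa\,\sigma(\ell_j)^2.
\end{equation}
Since $\ell_j\leq M^{-j}$, we have $\sum_j\sigma(\ell_j)^2\leq\sum_j(1+j)^{-12/11}<\infty$. By \eqref{size}, $W_0\geq-C$ and
\[W_j\leq C(|v_j|+\theta_j)-|v_j|^2-\Gamma^{i_j}\theta_j^2\leq C-\tfrac12\big(|v_j|^2+\Gamma^{i_j}\theta_j^2\big).\]
Summing \eqref{monotone} therefore gives
\begin{equation}\label{budget}
\sup_j\big(|v_j|^2+\Gamma^{i_j}\theta_j^2\big)+\sum_jG_j+\sum_j\ \sum_{l\text{ reset at step }j}8^{-l}\leq C,
\end{equation}
with $C$ depending only on $\bbG$. By \eqref{anchor}, the vectors
\[\xi_j:=\nabla P_j(v_j)=2v_j+2\sum_l2^{-l}(v_j-q_{j,l})\]
satisfy $|\xi_j|\leq2|v_j|+1$. So there is $b$, independent of $f$, such that the route has budget $b$ and $|\xi_j|\leq b$ for all $j$. The cells $U(S_j)$ are nested, nonempty and compact. Choose $z$ in their intersection and put $x=\pi(z)\in N_b$.

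By \eqref{budget}, each $l$ is reset only finitely often, so $q_{j,l}$ is eventually constant in $j$. Then \eqref{anchor} shows that $(v_j)$ is a Cauchy sequence. By dominated convergence, $\xi_j$ converges to some $\xi\in\bbR^r$.

\medskip
\emph{Differentiability at $x$.} From \eqref{budget} we have $\Lambda^{i_j}\leq C\theta_j^{-1/60}$. Since $\theta_j\leq C$, this gives
\begin{equation}\label{tolerance}
0<E_j\leq\Lambda^{i_j}\theta_j^{3/2}\ell_j\leq C\theta_j^{4/3}\ell_j.
\end{equation}
Hence $E_j\to0$. By Lemma \ref{successor} the tolerance can decrease only at inner descents. So these occur at infinitely many steps $j_1<j_2<\cdots$, and
\begin{equation}\label{slow}
E_{j_\nu}\leq\Lambda^2E_{j_{\nu+1}}\qquad\text{for all }\nu.
\end{equation}

Let $\rho_\nu=\theta_I\ell_I$, where $I$ is the first arc of the pair reached by step $j_\nu$. No profitable detour was available at that step, so Proposition \ref{flat} gives
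\begin{equation}\label{approx}
|f(xw)-f(x)-\langle\xi_{j_\nu},p(w)\rangle|\leq CE_{j_\nu}\qquad\text{whenever }d(w)\leq\rho_\nu.
\end{equation}
We have $\theta_{j_\nu}\ell_{j_\nu}/C\leq\rho_\nu\leq\theta_{j_\nu}\ell_{j_\nu}$, and $\sum_\nu\theta_{j_\nu}^2<\infty$ by \eqref{budget}. Thus $\rho_\nu\to0$, and \eqref{tolerance} shows that
\[\eta_\nu:=E_{j_\nu}/\rho_\nu\leq C\theta_{j_\nu}^{1/3}\to0.\]

Given $w$ with $0<d(w)\leq\rho_1$, let $\nu$ be the largest index with $d(w)\leq\rho_\nu$. Then $\rho_{\nu+1}<d(w)$, so \eqref{slow} gives $E_{j_\nu}\leq\Lambda^2\eta_{\nu+1}d(w)$. By \eqref{approx},
\[|f(xw)-f(x)-\langle\xi,p(w)\rangle|\leq\big(C\eta_{\nu+1}+|\xi_{j_\nu}-\xi|\big)\,d(w).\]
Since $\nu\to\infty$ as $w\to1$, the function $f$ is Pansu differentiable at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N=N_b$ with $b$ as in Proposition \ref{uds}. Then (1) holds, and Proposition \ref{count} gives compactness and (2). By (2), the upper Minkowski dimension of $N$ is at most one. By Remark \ref{lower}, its Hausdorff dimension is at least one. Hence all three dimensions equal one.
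\end{proof}

\begin{thebibliography}{99}
\bibitem{BLU07} Bonfiglioli, A., Lanconelli, E., Uguzzoni, F.: \emph{Stratified Lie Groups and Potential Theory for Their Sub-Laplacians}, Springer Monographs in Mathematics (2007).
\bibitem{BP87} Borwein, J. M., Preiss, D.: \emph{A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions}, Trans. Amer. Math. Soc. 303 (1987), 517--527.
\bibitem{DMMPR} De Philippis, G., Marchese, A., Merlo, A., Pinamonti, A., Rindler, F.: \emph{On the converse of Pansu's theorem}, arXiv:2211.06081.
\bibitem{DM11} Dor\'e, M., Maleva, O.: \emph{A compact null set containing a differentiability point of every Lipschitz function}, Math. Ann. 351 (2011), 633--663.
\bibitem{DM12} Dor\'e, M., Maleva, O.: \emph{A compact universal differentiability set with Hausdorff dimension one}, Israel J. Math. 191 (2012), 889--900.
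\bibitem{DM16} Dymond, M., Maleva, O.: \emph{Differentiability inside sets with upper Minkowski dimension one}, Michigan Math. J. 65 (2016), 613--636.
\bibitem{Kre74} Krener, A. J.: \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control 12 (1974), 43--52.
\bibitem{LPS19} Le Donne, E., Pinamonti, A., Speight, G.: \emph{Universal differentiability sets and maximal directional derivatives in Carnot groups}, J. Math. Pures Appl. 121 (2019), 83--112.
\bibitem{MZ06} Mal\'y, J., Zelen\'y, M.: \emph{A note on Buczolich's solution of the Weil gradient problem: a construction based on an infinite game}, Acta Math. Hungar. 113 (2006), 145--158.
\bibitem{Pan89} Pansu, P.: \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. (2) 129 (1989), 1--60.
\bibitem{PS17} Pinamonti, A., Speight, G.: \emph{A measure zero universal differentiability set in the Heisenberg group}, Math. Ann. 368 (2017), 233--278.
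\bibitem{PS20} Pinamonti, A., Speight, G.: \emph{Universal differentiability sets in Carnot groups of arbitrarily high step}, Israel J. Math. 240 (2020), 445--502.
\bibitem{Pre90} Preiss, D.: \emph{Differentiability of Lipschitz functions on Banach spaces}, J. Funct. Anal. 91 (1990), 312--345.
\bibitem{SZ26} Speight, G., Zimmerman, S.: \emph{Quotient maps, pliability, and Lusin approximation in Carnot groups}, arXiv:2611.31017.
\bibitem{Sus76} Sussmann, H. J.: \emph{Some properties of vector field systems that are not altered by small perturbations}, J. Differential Equations 20 (1976), 292--315.
\bibitem{Zah46} Zahorski, Z.: \emph{Sur l'ensemble des points de non-d\'erivabilit\'e d'une fonction continue}, Bull. Soc. Math. France 74 (1946), 147--178.
\end{thebibliography}
\end{document}
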